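\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{qt}{Question}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\DD}{\mathbb D}
\newcommand{\BB}{\mathbb B}
\newcommand{\KK}{\mathbb K}
\newcommand{\VV}{\mathbb V}
\newcommand{\WW}{\mathbb W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\tM}{\widetilde M}
\newcommand{\gd}{\gamma d}
\newcommand{\To}{\longrightarrow}
\DeclareMathOperator{\ini}{in}
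\DeclareMathOperator{\Wr}{Wr}
\DeclareMathOperator{\codim}{codim}

\title[Invariance of the $\Gamma$-dimension]{Smooth families and the dimension of the Shafarevich variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the $\Gamma$-dimension, that is, the dimension of the Shafarevich variety, is constant in every smooth projective family. No assumption is made on the fundamental group. Combining the method with the recent abelianity theorem for special manifolds, we obtain the same result for all families of compact K\"ahler manifolds. This answers a question of Koll\'ar and proves conjectures of Campana--Claudon and of de Oliveira--Katzarkov--Ramachandran. The main tool is a lower bound, valid at every point, for the jets of bounded holomorphic sections on a Galois covering of a quasi-projective manifold.
\end{abstract}

\maketitle

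\section{Introduction}\label{sec:intro}

Campana \cite{Cam94} and Koll\'ar \cite{Kol93} attached to a compact K\"ahler manifold $X$ an almost holomorphic fibration, its \emph{$\Gamma$-reduction} or \emph{Shafarevich map}. The fibre through a very general point is the largest subvariety whose fundamental group has finite image in $\pi_1(X)$. The dimension of the base is the \emph{$\Gamma$-dimension} $\gd(X)$. When $\gd(X)=\dim X$, one says that $\pi_1(X)$ is \emph{generically large}.

Much of what is known about K\"ahler groups goes through this fibration. For a linear group, its base is essentially a smooth family of tori over a projective manifold \cite{CCE15}. Claudon deformed that family to show that linear K\"ahler groups are projective \cite{Cla18}, and Jiang and Li have now removed the linearity assumption from this conclusion \cite{JL26}. In these arguments only an auxiliary object is deformed. What happens to the fibration when $X$ itself is deformed is an older problem. By a \emph{K\"ahler family} we mean a proper holomorphic submersion over a connected base whose fibres are connected K\"ahler manifolds.

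\begin{qt}\label{qt:main}
Is the $\Gamma$-dimension constant in a smooth projective family? Is it constant in a K\"ahler family?
\end{qt}

The question is due to Koll\'ar \cite[18.4]{Kol95}, and a positive answer for K\"ahler families is the conjecture of Campana and Claudon \cite[Conjecture 2]{Cla10}. A weaker conjecture, originating in the work of de Oliveira, Katzarkov and Ramachandran \cite{dOKR02}, predicts that generic largeness survives small deformations. Claudon answered Question \ref{qt:main} for surfaces and for threefolds not of general type \cite{Cla10}. In higher dimension, Deng, Mese and Wang \cite{DMW24} proved lower semicontinuity for projective families with linear fundamental group. They also proved constancy when there is an almost faithful reductive representation which is rigid and integral. These results rely on harmonic maps and on the methods of the linear Shafarevich conjecture. For general groups, however, the universal covering need not be holomorphically convex \cite{OAI26b}.

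We answer Question \ref{qt:main} in all dimensions and for all groups.

\begin{thm}\label{th:projective}
Let $\cX\to T$ be a smooth projective morphism with connected fibres over a connected base. Then $\gd(X_t)$ does not depend on $t\in T$. More generally, this holds for the $\Gamma$-dimension relative to $\pi_1(X_t)/\Lambda$, where $\Lambda$ is any characteristic subgroup.
\end{thm}

The last assertion covers the Shafarevich variety of the algebraic fundamental group, and that of all linear (or reductive) representations of a given rank.

\begin{thm}\label{th:kahler}
The $\Gamma$-dimension is constant in every K\"ahler family.
\end{thm}

The proof of Theorem \ref{th:projective} uses only classical results. That of Theorem \ref{th:kahler} uses in addition the abelianity theorem of the preprint \cite{OAI26a}, stated below as Theorem \ref{th:abelianity}. It is invoked once, and is not needed if all the fibres are projective.

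\begin{cor}\label{cor:large}
Let $\pi:\cX\to\DD$ be a K\"ahler family over a disc and let $p=\gd(X_0)$.
\begin{enumerate}[$(i)$]
\item If one fibre has generically large fundamental group, then so do all the others.
\item The $\Gamma$-reduction of $X_0$ deforms. More precisely, there is a proper submersion $(g,\pi):\cN\to\BB^p\times\DD_\varepsilon$ from an open subset of $\cX$ onto the product of a ball and a small disc around $0$, such that $g$ induces the $\Gamma$-reduction of $X_t$ on $\cN\cap X_t$ for every $|t|<\varepsilon$.
\end{enumerate}
\end{cor}

The method also gives a statement of weak Lefschetz type. The theorems of Nori and Napier--Ramachandran (see \cite{NR98}) concern ample normal bundles, whereas here nefness suffices.

\begin{thm}\label{th:nef}
Let $F$ be a connected closed submanifold with nef normal bundle in a projective manifold $X$. For every homomorphism $\pi_1(X)\to\Gamma$ we have
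\[
\gd(X,\Gamma)\le\gd(F,\Gamma)+\codim F .
\]
\end{thm}

Let us describe the strategy. Theorem \ref{th:projective} is false for an arbitrary normal subgroup $\Lambda$. For a product $E\times E'$ of elliptic curves, the $\Gamma$-dimension relative to $\pi_1(E)$ is $1$, and it becomes $2$ on a nearby simple abelian surface. Some global input is therefore needed. We take the base to be an \emph{algebraic} curve and work on a Galois covering of the quasi-projective total space.

On this covering we count the $N$-jets of bounded sections of a fixed line bundle. At a general point they span a space of dimension at least $cN^{\gamma+1}$, where $\gamma$ is the $\Gamma$-dimension of the very general fibre (Paragraph \ref{subs:general}). The supremum of all Wronskians of these sections is invariant under the Galois group. It thus descends to the algebraic variety, where its order of vanishing is bounded by a degree. This shows that the same growth holds at \emph{every} point (Paragraph \ref{subs:wronskian}). On the other hand, near a general fibre of the $\Gamma$-reduction of $X_0$ the dimension is $O(N^{\gd(X_0)+1})$ (Paragraph \ref{subs:compact}). Hence $\gamma\le\gd(X_0)$, and the opposite inequality is known.

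A K\"ahler family has no algebraic base. In Section \ref{sec:kahler} we separate, as in \cite{Cla18,JL26}, a projective base from an abelian part. We approximate the family of bases by an algebraic family, and we control the abelian part by Hodge theory.

\section{Bounded sections on Galois coverings}\label{sec:sections}

\subsection{The $\Gamma$-reduction in families}\label{subs:reduction}

Let $X$ be a connected complex manifold and $\pi_1(X)\to\Gamma$ a homomorphism, with associated principal $\Gamma$-covering $\widetilde X\to X$. A subset of $X$ is called \emph{$\Gamma$-finite} if it is the image of a compact connected analytic subset of $\widetilde X$. For a compact irreducible subvariety, this means that the fundamental group of its normalization has finite image in $\Gamma$. One may equivalently use a smooth dense Zariski open subset.

\begin{thm}[\cite{Cam94,Kol93}, see also \cite{CCE15}]\label{th:reduction}
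If $X$ is compact K\"ahler, there is an almost holomorphic fibration of $X$ whose general fibres are $\Gamma$-finite, and such that every $\Gamma$-finite subset meeting a very general fibre is contained in it.
\end{thm}

We call it the \emph{$\Gamma$-reduction} and denote by $\gd(X,\Gamma)$ the dimension of its base. The next lemma is essentially \cite[\S1]{Cla10}.

\begin{lem}\label{lem:limits}
Let $\pi:M\to T$ be either a K\"ahler family over a disc, or a surjective projective morphism with connected fibres from a connected manifold to a smooth curve. Fix $\pi_1(M)\to\Gamma$. Assume that, for uncountably many $t$, the fibre $M_t$ is smooth and its $\Gamma$-reduction has $d$-dimensional fibres. Then the space of relative $d$-cycles has an irreducible component $Z$, proper over $T$, with the following properties: its general member is irreducible and reduced, its members cover $M$, and all of them have $\Gamma$-finite support.

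In particular, in a K\"ahler family over a disc, $\gd(M_t,\Gamma)$ takes its maximal value for all $t$ outside a countable set.
\end{lem}

\begin{proof}
There is a Hermitian metric on $M$ which is K\"ahler on the fibres. Over a compact subset of $T$, the members of a component of the relative cycle space have bounded volume. The components are therefore proper over $T$, by Bishop's theorem. They are countably many, so one of them, $Z$, contains the general fibres of the $\Gamma$-reduction of $M_t$ for uncountably many $t$. The union of its members is a closed analytic subset containing uncountably many fibres, hence is $M$.

Members close to a smooth $\Gamma$-finite member lie in a tubular neighbourhood of it. By generic topological triviality, the general member of $Z$ therefore lifts to a compact irreducible subvariety of the covering, of constant degree over it. Now let a sequence of general members tend to an arbitrary member. Their lifts have bounded volume, hence bounded diameter by Lelong's inequality. After translation by $\Gamma$ they stay in a compact set. By Bishop's theorem a subsequence converges to a compact connected analytic subset, which maps onto the support of the limit cycle.
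\end{proof}

\begin{lem}\label{lem:deform}
Let $\pi:\cX\to\DD$ be a K\"ahler family and fix $\pi_1(\cX)\to\Gamma$. Assume that $p=\gd(X_0,\Gamma)$ is equal to the very general value of $\gd(X_t,\Gamma)$. Then there are an open subset $\cN\subset\cX$ and a surjective proper submersion $(g,\pi):\cN\to\BB^p\times\DD_\varepsilon$ whose fibres are $\Gamma$-finite.
\end{lem}

\begin{proof}
Take $Z$ as in Lemma \ref{lem:limits}. Let $t$ be very general or $t=0$, and let $x$ lie on a very general fibre of the $\Gamma$-reduction of $X_t$. A member of $Z$ through $x$ is a multiple of this fibre, and the multiple is determined by the homology class. So there is exactly one such member. The proper map from the incidence variety of $Z$ to $\cX$ is thus bimeromorphic. By Zariski's main theorem, it is an isomorphism over a neighbourhood of a very general fibre $F$ of the $\Gamma$-reduction of $X_0$.

We obtain a proper holomorphic map $\psi$ from a neighbourhood of $F$ onto an open subset $Z'$ of the normalization of $Z$. Its fibres are the supports of the corresponding cycles, and $\dim Z'=p+1$. Write $\pi=\tau\circ\psi$. At a general point $z$ of $\tau^{-1}(0)$ the normal space $Z'$ is smooth, and $d\tau\neq0$ because $\pi$ is a submersion. By Sard's theorem, $\psi|_{X_0}$ is a submersion onto $\tau^{-1}(0)$ along $\psi^{-1}(z)$. Hence $\psi$ is a submersion along this fibre, and it remains to complete $\tau$ to a coordinate system at $z$.
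\end{proof}

\subsection{Existence of bounded sections}\label{subs:existence}

In Paragraphs \ref{subs:existence}--\ref{subs:wronskian}, $M$ is a smooth quasi-projective variety of dimension $n\ge1$ and $q:\tM\to M$ is a connected Galois covering with group $\Gamma$. Fix a smooth projective compactification $\overline M$ whose boundary is a divisor $D$, possibly empty. Given a Hermitian line bundle $L$ on $\overline M$, let $\cH_m$ be the space of \emph{bounded} holomorphic sections of $q^*L^m$. The group $\Gamma$ acts on $\cH_m$ by isometries of the supremum norm, and $\cH_m\cdot\cH_{m'}\subset\cH_{m+m'}$.

\begin{lem}\label{lem:peak}
One can choose $L$ with the following property. For every $x\in\tM$ there is $s\in\cH_1$ such that $s(x)\ne0$ and such that, for every $y\in\tM$, $|s(gy)|\to0$ when $g\to\infty$ in $\Gamma$.
\end{lem}

\begin{proof}
Let $H$ be very ample on $\overline M$, with a Fubini--Study metric of curvature $\omega$. Let $(\sigma_i)$ be a basis of the sections of $H$ vanishing at $q(x)$, and put $\varphi=n\log\sum|\sigma_i|^2$. With the weight $e^{-\varphi}$, the bundle $H^{n+1}$ has curvature at least $\omega$.

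Take a local frame $e$ of $q^*(K_{\overline M}\otimes H^{n+1})$ at $x$ and a cut-off function $\chi$ with small support, equal to $1$ near $x$. Since $\tM$ carries a complete K\"ahler metric, the $L^2$ estimates of \cite{Dem82} give a solution of $\bar\partial u=\bar\partial(\chi e)$ with $\int|u|^2e^{-\varphi\circ q}\,q^*\omega^n<\infty$. Then $u(x)=0$, and $s_0=\chi e-u$ is an $L^2$ holomorphic section with $s_0(x)\ne0$.

Let $\sigma_D$ be the canonical section of $\cO(D)$. For a small constant $c>0$, a coordinate ball of radius $c|\sigma_D(q(y))|$ around $q(y)$ lies in $M$, and lifts to a ball $B_y$ around $y$. The mean value inequality gives
\[
|s_0(y)|\,|\sigma_D(q(y))|^n\le C\,\|s_0\|_{L^2(B_y)} .
\]
The translates of $B_y$ are disjoint. So we can take $L=K_{\overline M}\otimes H^{n+1}\otimes\cO(nD)$ and $s=s_0\,q^*\sigma_D^n$.
\end{proof}

We fix such an $L$, and we set
\[
h_m(x,N)=\dim\operatorname{Im}\big(\cH_m\To q^*L^m\otimes\cO_x/\mathfrak m_x^N\big),\qquad
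r_m(N)=\max_{x\in\tM}h_m(x,N).
\]
The maximum is attained outside a proper analytic subset.

Consider a coordinate ball in $\tM$ on which $q^*L$ is trivialized. Let $\KK$ be its field of meromorphic functions, $\cD=\KK[\partial_1,\dots,\partial_n]$ the ring of linear differential operators, and $I_m\subsetneq\cD$ the left ideal of operators annihilating $\cH_m$. The number $r_m(N)$ is the generic rank of the matrix $(\partial^\alpha s)_{|\alpha|<N,\,s\in\cH_m}$. It is thus the dimension over $\KK$ of the image in $\cD/I_m$ of the operators of order $<N$. For large $N$ it is consequently a nonzero polynomial in $N$, of some degree $\delta_m\le n$. We put
\[
\delta=\max_{m\ge1}\delta_m .
\]

\subsection{Jets at a general point}\label{subs:general}

We show that a deficiency $\delta<n$ is always explained by subvarieties which are proper over $M$. For compact $M$ with generically large fundamental group, this is close to the results of Takayama \cite{Tak99}, which are obtained by another method.

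\begin{prop}\label{prop:general}
On some nonempty open subset $\Omega\subset\tM$ there are $n-\delta$ holomorphic vector fields, independent at each point, with the following property. Every germ of an integral curve of one of them is contained in an irreducible closed analytic subset $Y\subset\tM$ such that $q|_Y$ is proper.
\end{prop}

\begin{proof}
We work on a ball as above. For a real number $\lambda\ge1$, give weight $1$ to $\partial_1$ and weight $\lambda$ to $\partial_2,\dots,\partial_n$. The graded ring of $\cD$ is $\KK[\xi_1,\dots,\xi_n]$. We write $\ini_\lambda P$ for the part of highest weight of an operator $P$, so that the graded module of $\cD/I_m$ is $\KK[\xi]/\ini_\lambda I_m$. Let $V_m^\lambda\subset\overline\KK^{\,n}$ be the zero set of $\ini_\lambda I_m$. The weight of a monomial lies between its degree and $\lambda$ times its degree. Comparing growth, we get $\dim V^\lambda_m=\delta_m$. Each irreducible component of $V_m^\lambda$ has a homogeneous ideal, and so contains the origin.

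\smallskip\noindent\emph{Step 1: $V_m^\lambda+V_{m'}^\lambda\subset V_{m+m'}^\lambda$.}
Evaluation maps $\cD/I_m\otimes_\KK\cD/I_{m'}$ injectively to the space of bilinear maps $\cH_m\times\cH_{m'}\to\KK$. Indeed, let $(P_i)$ and $(P'_j)$ be bases of the two factors, and suppose that $\sum c_{ij}(P_is)(P'_js')=0$ for all $s,s'$. Fixing $s'$ gives $\sum_jc_{ij}P'_js'=0$ for each $i$, whence $c_{ij}=0$.

An operator $P=\sum c_\alpha\partial^\alpha\in I_{m+m'}$ annihilates all products $ss'$. By the Leibniz rule,
\[
\sum_{\beta\le\alpha} c_\alpha\binom{\alpha}{\beta}\,\partial^\beta\otimes\partial^{\alpha-\beta}=0
\quad\text{in }\cD/I_m\otimes_\KK\cD/I_{m'} .
\]
Taking the part of highest weight, we see that $(\ini_\lambda P)(\xi+\eta)$ is zero in $\KK[\xi]/\ini_\lambda I_m\otimes_\KK\KK[\eta]/\ini_\lambda I_{m'}$. This is the claim.

\smallskip
From now on we fix $m$ with $\delta_m=\delta$, and we write $I=I_m$ and $V^\lambda=V_m^\lambda$.

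\smallskip\noindent\emph{Step 2: $V^\lambda$ is a linear subspace.}
Consider the Zariski closures of the finite sums of components of $V^\lambda$ in which every component occurs. They are irreducible, they contain $V^\lambda$, and they have dimension at most $\delta$ by Step 1. As $\dim V^\lambda=\delta$, they all equal $V^\lambda$. Thus $V^\lambda$ is closed and stable under addition. In characteristic zero this makes it a linear subspace, and it is defined over $\KK$.

\smallskip
The linear equations of $V^1$ are $n-\delta$ independent meromorphic vector fields. We shrink the ball so that they are holomorphic and independent at each point. Let $v$ be one of them. By the Nullstellensatz, a power of $v$ is the principal symbol of an operator annihilating $\cH_m$. We shrink the ball again and choose coordinates in which $v=\partial_1$. Steps 1 and 2 apply in these new coordinates.

\smallskip\noindent\emph{Step 3: $I$ contains a nonzero element of $\KK[\partial_1]$.}
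Let $S$ be the set of $\lambda\ge1$ such that $\ini_\lambda P$ is a power of $\xi_1$ for some $P\in I$. We have $1\in S$. For a given $P$, the condition is open in $\lambda$ and persists when $\lambda$ decreases. Hence $S=[1,\lambda_0)$ with $1<\lambda_0\le\infty$.

We now use a standard argument on Gr\"obner bases (compare \cite[Chapter 1]{SST00}). Write monomials as $\xi_1^a\xi'^\beta$. Let $\prec_\lambda$ be the monomial order which compares first $a+\lambda|\beta|$, then $a$, then $\beta$ lexicographically. For $\lambda=\infty$ we compare first $|\beta|$, then $a$, then $\beta$. Let $J_\lambda$ be the monomial ideal formed by the leading monomials of elements of $I$. The monomials outside $J_\lambda$ give a basis of $\cD/I$.

Choose finitely many operators in $I$ whose leading monomials generate $J_{\lambda_0}$. They have the same leading monomials for $\prec_\lambda$ when $\lambda<\lambda_0$ is close enough to $\lambda_0$. Thus $J_{\lambda_0}\subset J_\lambda$, and equality holds because two nested bases coincide. Since $\lambda\in S$, some $P\in I$ has leading monomial $\xi_1^k$ for $\prec_{\lambda_0}$.

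Suppose that $\lambda_0$ is finite. Then $\ini_{\lambda_0}P$ does not vanish on the $\xi_1$-axis, so this axis is not contained in $V^{\lambda_0}$. By Step 2, some linear equation of $V^{\lambda_0}$ involves $\xi_1$. The ideal of $V^{\lambda_0}$ is homogeneous and $\lambda_0\ne1$, so $\xi_1$ itself vanishes on $V^{\lambda_0}$. The Nullstellensatz gives $\lambda_0\in S$, a contradiction. Hence $\lambda_0=\infty$, and then $P\in\KK[\partial_1]$.

\smallskip\noindent\emph{Step 4: conclusion.}
We treat the $n-\delta$ vector fields in turn. We then choose $\Omega$ on which all the resulting ordinary differential equations are monic with holomorphic coefficients. If $C\subset\Omega$ is a germ of an integral curve, the sections vanishing on $C$ form a subspace of finite codimension in $\cH_m$. Let $Y$ be an irreducible component of their common zero set which contains $C$. The space $\cH_m|_Y$ is finite-dimensional.

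If $q|_Y$ is not proper, there are points $g_jx_j\in Y$ with $x_j\to x$ in $\tM$ and $g_j\to\infty$ in $\Gamma$. Take $s$ as in Lemma \ref{lem:peak} for the point $x$, and put $s_j(y)=s(g_j^{-1}y)^m$. These sections tend to $0$ pointwise. By finite-dimensionality they tend to $0$ uniformly on $Y$. But $|s_j(g_jx_j)|\to|s(x)|^m\neq0$, which is absurd.
\end{proof}

\subsection{Jets at an arbitrary point}\label{subs:wronskian}

The next proposition is the heart of the paper. Comparing the degree of a Wronskian with its order of vanishing is a classical device, familiar from the Pl\"ucker formulas and from Shidlovskii's lemma. Here an individual Wronskian has no degree, but the envelope of all of them does.

\begin{prop}\label{prop:wronskian}
For every $x\in\tM$ and every $m\ge1$ there is an integer $\kappa$ such that
\[
h_m(x,\kappa N)\ge\tfrac12\,r_m(N)\qquad\text{for all }N\ge1 .
\]
In particular, if there is one point $x$ such that $h_m(x,N)=O(N^c)$ for each $m$, then $\delta\le c$.
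\end{prop}

\begin{proof}
Let $U$ be an affine neighbourhood of $q(x)$ in $M$ carrying algebraic \'etale coordinates and an algebraic frame $e$ of $L$. We embed $U$ as a closed subvariety of an affine space. The coordinate vector fields $\partial_i$ are restrictions of polynomial vector fields. So there is $a>0$ such that their flows, starting from $y\in U$, exist and remain within distance $1$ of $y$ for complex times of modulus at most $c(1+|y|)^{-a}$. Increasing $a$, we may also assume that $|e(y)|^{-1}\le C(1+|y|)^a$.

We use $e^m$ to view elements of $\cH_m$ as functions on $q^{-1}(U)$. Cauchy's inequality along the lifted flows gives, by induction on $|\alpha|$,
\begin{equation}\label{eq:cauchy}
|\partial^\alpha s(y)|\le C_\alpha\,\|s\|\,(1+|q(y)|)^{a(m+|\alpha|)} .
\end{equation}

Fix $N$ and put $r=r_m(N)$. There are multi-indices $\alpha_1,\dots,\alpha_r$ of length $<N$ such that the determinant
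\[
\Wr(s_1,\dots,s_r)=\det\big(\partial^{\alpha_j}s_i\big)
\]
is not identically zero for some $s_1,\dots,s_r\in\cH_m$. Define
\[
\varphi=\log\sup\big\{|\Wr(s_1,\dots,s_r)|\ :\ s_i\in\cH_m,\ \|s_i\|\le1\big\}.
\]
The supremum is taken over a locally bounded, hence equicontinuous, family of holomorphic functions. So $\varphi$ is plurisubharmonic, and it is not identically $-\infty$. It is $\Gamma$-invariant and therefore \emph{descends to $U$}. By \eqref{eq:cauchy},
\[
\varphi(y)\le a(m+N)\,r\,\log(1+|y|)+O(1).
\]

Choose a general linear projection $U\to\CC^n$. It is finite of some degree $d$, it is \'etale at $q(x)$, and $|y|$ grows at most linearly in terms of the image of $y$. The sum of $\varphi$ over the fibres is a plurisubharmonic function on $\CC^n$, bounded above by $d\,a(m+N)r\log(1+|w|)+O(1)$. Its Lelong numbers are thus at most $d\,a(m+N)r$. It follows that the Lelong number of $\varphi$ at $x$ satisfies
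\begin{equation}\label{eq:upper}
\nu(\varphi,x)\le c_0Nr,\qquad c_0=d\,a(m+1),
\end{equation}
where $c_0$ does not depend on $N$.

Now take an integer $\kappa\ge2c_0+1$ and put $h=h_m(x,\kappa N)$. We may assume that $h<r$. Any $r$-dimensional subspace of $\cH_m$ has a basis in which $r-h$ elements vanish at $x$ to order at least $\kappa N$. A change of basis multiplies $\Wr$ by a nonzero constant. So \emph{every} function $\Wr(s_1,\dots,s_r)$ vanishes at $x$ to order at least $(r-h)(\kappa-1)N$. By the Schwarz lemma,
\[
\nu(\varphi,x)\ge2c_0N(r-h).
\]
Together with \eqref{eq:upper}, this gives $h\ge r/2$.
\end{proof}

\subsection{Jets along a compact subset}\label{subs:compact}

It remains to bound the jets from above near a compact subvariety of the covering. This part of the argument is in the spirit of \cite{NR98}.

\begin{lem}\label{lem:upper}
Let $t$ be a holomorphic function on a complex manifold $V$, and let $V_0$ be the complex subspace $\{t=0\}$. Let $z_1,\dots,z_p\in\cO(V_0)$ have compact common zero set $W$, and let $x\in W$. Then, for every line bundle $E$ on $V$, the image of $H^0(V,E)$ in $E\otimes\cO_x/\mathfrak m_x^N$ has dimension $O(N^{p+1})$.
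\end{lem}

\begin{proof}
Lift the $z_i$ locally to $V$. The ideal $J=(t,z_1,\dots,z_p)$ is globally defined and $J_x^N\subset\mathfrak m_x^N$. So it suffices to bound $h^0(E\otimes\cO_V/J^N)$.

Order the monomials $t^az^\beta$ first by total degree, then by $a$, then lexicographically. For $\alpha=(a,\beta)$, let $\cI_{\ge\alpha}$ and $\cI_{>\alpha}$ be the ideals generated by the monomials with exponent $\ge\alpha$ and $>\alpha$ respectively. Another choice of lifts replaces $z_i$ by $z_i+th_i$, and this changes $t^az^\beta$ by an element of $\cI_{>\alpha}$. These ideals are therefore globally defined, and $\cI_{\ge\alpha}/\cI_{>\alpha}$ is generated by a global section. It is thus isomorphic to $\cO_V/\mathfrak a_\alpha$ for a coherent ideal $\mathfrak a_\alpha\supset J$. Since the order is compatible with multiplication, $\mathfrak a_\alpha\subset\mathfrak a_{\alpha+\alpha'}$.

Only finitely many distinct ideals $\mathfrak a_\alpha$ occur. Otherwise Dickson's lemma would produce a strictly increasing sequence of coherent ideals on the compact space defined by $J$. The numbers $h^0(E\otimes\cO_V/\mathfrak a_\alpha)$ are therefore bounded. The lemma follows, since there are $O(N^{p+1})$ monomials of degree $<N$.
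\end{proof}

We can now prove the statement from which Theorems \ref{th:projective} and \ref{th:kahler} will both be deduced. The central fibre is allowed to be singular, as is needed for the second.

\begin{thm}\label{th:degeneration}
Let $\pi:M\to T$ be a surjective projective morphism with connected fibres from a smooth quasi-projective variety of dimension $b+1$ to a smooth algebraic curve. Let $\tM\to M$ be the covering associated with a homomorphism $\pi_1(M)\to\Gamma$, and let $0\in T$. Assume that an open subset of the scheme-theoretic fibre $\tM_0$ carries $p$ holomorphic functions whose common zero set is compact and nonempty. Then every point of $M$ lies on a $\Gamma$-finite subset of a fibre of $\pi$, of pure dimension at least $b-p$.
\end{thm}

\begin{proof}
By Lemma \ref{lem:limits}, it suffices to find uncountably many smooth fibres with $\gd(M_t,\Gamma)\le p$. For this purpose we may remove from $T$ some points other than $0$, so that its universal covering $\widetilde T\to T$ is infinite. We then replace $\tM$ by a connected component of $\tM\times_T\widetilde T$. Over a small disc in $T$, the connected components of the new covering are copies of those of the old one. So neither the hypothesis nor the $\Gamma$-reductions of the fibres are changed.

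Lemma \ref{lem:upper} and Proposition \ref{prop:wronskian} give $\delta\le p+1$. Proposition \ref{prop:general} thus provides at least $b-p$ independent vector fields on an open set $\Omega$. Let $Y$ be one of the associated analytic subsets. The map $Y\to T$ is proper and factors through $\widetilde T$. If it were not constant, the proper map $Y\to\widetilde T$ would be surjective, and the fibres of $Y\to T$ would not be compact. Hence $Y$ is compact and lies in a fibre.

Let $M_t$ be a smooth fibre meeting $q(\Omega)$. At a very general point of $M_t\cap q(\Omega)$, our vector fields are tangent to the fibre of the $\Gamma$-reduction, by Theorem \ref{th:reduction}. This fibre therefore has dimension at least $b-p$.
\end{proof}

\section{From K\"ahler families to algebraic ones}\label{sec:kahler}

\subsection{The algebraic reduction in a family}\label{subs:algebraic}

In this paragraph and the next, $\cX\to\DD$ is a K\"ahler family of relative dimension $n$, and $G=\pi_1(\cX)=\pi_1(X_t)$. Our aim is to compare $X_0$ with the very general fibre. We may therefore shrink $\DD$ and make base changes $t\mapsto t^k$.

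\begin{thm}\label{th:abelianity}
\begin{enumerate}[$(i)$]
\item \cite[Theorem 2.39]{Cam04} The very general fibre of the algebraic reduction of a compact K\"ahler manifold is special.
\item \cite[Theorem 1.1]{OAI26a} The fundamental group of a special compact K\"ahler manifold is virtually abelian.
\end{enumerate}
\end{thm}

These two results were combined in the same way in \cite{JL26}.

\begin{lem}\label{lem:model}
After shrinking and base change, there exist a projective morphism $\cB\to\DD$ from a manifold, a divisor $D\subset\cB$, a modification $\mu:\cX'\to\cX$ with $\cX'$ smooth, and a surjective morphism $f:\cX'\to\cB$ over $\DD$ with connected fibres, such that:
\begin{enumerate}[$(i)$]
\item $B_0+D$ is a reduced divisor with simple normal crossings, and $(\cB,D)$ is log smooth over $\DD^*$;
\item for $t\ne0$, the fibre $X'_t$ is a smooth modification of $X_t$;
\item $f$ is a submersion over $\cB^\circ=\cB\setminus(B_0\cup D)$, and the image $A\subset G$ of the fundamental group of its fibres over $\cB^\circ$ is a virtually abelian normal subgroup.
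\end{enumerate}
\end{lem}

\begin{proof}
For each $t$, realize the algebraic reduction as a meromorphic map from $X_t$ onto a submanifold of $\PP^{2n+1}$. Its graph is a point of the relative cycle space of $\cX\times\PP^{2n+1}$ over $\DD$. Among the irreducible closed analytic subsets containing uncountably many of these points, choose one, $\Sigma$, of minimal dimension. These points are then Zariski dense in $\Sigma$, and $\Sigma\to\DD$ is proper and surjective. The general member of $\Sigma$ is irreducible, reduced and of degree one over the corresponding $X_t$. It is thus the graph of a meromorphic map.

We apply generic smoothness to the proper map from a resolution of the universal cycle onto its image in $\Sigma\times\PP^{2n+1}$. It shows that, outside a proper analytic subset of $\Sigma$, the general fibres of these meromorphic maps have the same number of components and the same image of the fundamental group in $G$. By Zariski density they are connected, and by Theorem \ref{th:abelianity} this image is virtually abelian.

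Choose a holomorphic disc in $\Sigma$, centred at a point over $0$, which avoids this analytic subset and the fibre over $0$ except at its centre. After the corresponding base change we get a meromorphic map $\cX\dashrightarrow\PP^{2n+1}\times\DD$. We apply semistable reduction \cite{KKMS73} to its image, with a boundary containing the discriminant of a resolution of the map. We then resolve the indeterminacy and shrink $\DD$. Finally, $A$ is normal by the homotopy sequence of $f$ over $\cB^\circ$.
\end{proof}

\subsection{Making the base algebraic}\label{subs:base}

We keep the notation of Lemma \ref{lem:model}, and we put $Q=G/A$ and $b=\dim B_t$.

\begin{prop}\label{prop:base}
For very general $t$ we have $\gd(X_t,Q)=\gd(X_0,Q)$.
\end{prop}

\begin{proof}
Put $p=\gd(X_0,Q)$. By Lemma \ref{lem:limits}, it suffices to prove that $\gd(X_{t_1},Q)\le p$ for one parameter $t_1$ at which the maximum is attained.

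\smallskip\noindent\emph{Step 1: the group $Q$ seen on $\cB$.}
The homotopy sequence of $f$ gives a homomorphism $\rho:\pi_1(\cB^\circ)\to Q$. Each component of $B_0+D$ is dominated by a divisor of $\cX'$, whose meridian is trivial in $G$. So $\rho$ sends the meridians of $B_0+D$ to elements of finite order. The local fundamental groups of $\cB^\circ$ are generated by commuting meridians, and therefore have finite image.

For $t\neq0$, the restriction of $\rho$ to $\pi_1(B_t^\circ)$ is surjective. Its kernel $R$ is normally generated by the images of the meridians of the finitely many divisors of $X_t'$ lying over $D_t$. Each of these images is a \emph{local loop}, by which we mean a product of powers of the meridians of the components of $D_t$ through some point.

\smallskip\noindent\emph{Step 2: functions on the central fibre.}
Let $g:U\to\BB^p$ be the restriction of the $Q$-reduction of $X_0$ over a small ball on which it is a proper submersion. We choose it so that $F=g^{-1}(0)$ is a very general fibre. For $y\in B_0$, put $E_y=\mu(f^{-1}(y))\subset X_0$. By Step 1, the preimage under $f$ of a small ball around $y$ has a fundamental group with finite image in $Q$. So $E_y$ is $Q$-finite, and it is contained in $F$ as soon as it meets $F$.

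The set $V_0=\{y\in B_0:E_y\subset U\}$ is open, because $f$ is proper. For $y\in V_0$, the map $g$ is constant on the compact connected analytic set $E_y$. Let $z(y)$ be its value. The map $z:V_0\to\BB^p$ is continuous. Its graph is analytic, being the image of $f^{-1}(V_0)$ under the proper map $(f,g\circ\mu)$. A reduced normal crossing divisor is weakly normal, so $z$ is holomorphic. Its zero set
\[
W=z^{-1}(0)=f(\mu^{-1}(F))
\]
is compact and nonempty, and $f^{-1}(W)=\mu^{-1}(F)$. If $V$ is a small connected neighbourhood of $W$ in $\cB$, then $\mu(f^{-1}(V))$ lies in a tubular neighbourhood of $F$. Hence $\rho$ has finite image on $\pi_1(V\cap\cB^\circ)$.

\smallskip\noindent\emph{Step 3: approximation by an algebraic family.}
The family $\cB$ and the components of $D$ define a holomorphic map from $\DD$ to a product of Hilbert schemes. It lifts to a map $\phi$ from $\DD$ to a resolution $H$ of the Zariski closure of its image. Choose algebraic \'etale coordinates $u$ on $H$ at $\phi(0)$. We shrink $\DD$ so that $\phi$ is defined near the closed disc and takes its values in a coordinate chart, which we identify with an open subset of an affine space. We now fix a very general $t_1\in\DD^*$.

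By truncating a Taylor series, we find a \emph{polynomial} map of the form $\phi+t^2(t-t_1)\eta$, with $\eta$ holomorphic and as small as we like. We pull back the universal families by
\[
\phi_s(t)=\phi(t)+s\,t^2(t-t_1)\eta(t),\qquad |s|<2 .
\]
This gives a family of pairs $(\cB^s,D^s)\to\DD$ which is constant modulo $t^2$ and constant over $t=t_1$. Condition $(i)$ of Lemma \ref{lem:model} can be read modulo $t^2$ along the central fibre, and is open. So it holds for all $s$ if $\eta$ is small.

More precisely, take local coordinates $(x,y)$ on $\cB$ with $t=x_1\cdots x_k$ and $D=\{y_1\cdots y_l=0\}$. They extend to coordinates $(x,y,s)$ on the total space which satisfy the same equations and are unchanged on $\{t=0\}$. Away from $t=0$ we use log smooth coordinates including $t$ and $s$. We glue the local vector fields $\partial/\partial\operatorname{Re}s$ by a partition of unity and integrate. This yields a diffeomorphism of pairs
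\[
(\cB,D)\To(\cB^1,D^1)
\]
over $\DD$. It is the identity on $B_0$, and it is isotopic to the identity on the pair $(B_{t_1},D_{t_1})$. We use it to transport $\rho$ and $V$. The conclusions of Steps 1 and 2 about $\rho$, $z$, $W$ and $V$ then hold for $\cB^1$.

The equation $u(h)=\phi_1(t)$ defines an algebraic curve, \'etale over the $t$-line, which contains the graph of $\phi_1$ as an open subset. So $(\cB^1,D^1)$ is the restriction to $\DD$ of a projective family $(\cB_T,D_T)$ over a smooth connected affine curve $T\supset\DD$. After removing finitely many points outside $\DD$, this family is log smooth over $T^*=T\setminus\{0\}$. We put $\cB_T^\circ=\cB_T\setminus(B_0\cup D_T)$.

\smallskip\noindent\emph{Step 4: extension of the covering.}
The conjugacy classes of local loops with bounded exponents form a finite set, which is permuted by the monodromy. So the stabilizer of $R$ has finite index in $\pi_1(T^*)$. It contains the loop $\ell$ around $0$, because $\rho$ is defined over $\DD^*$. We replace $T^*$ by the corresponding finite covering, lift $\DD^*$ to it and fill in the origin. Then $R$ is normal in $\pi_1(\cB_T^\circ)$. As $T^*$ is aspherical, the quotient $\Pi$ is an extension
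\[
1\To Q\To\Pi\To\pi_1(T^*)\To1 .
\]
Since $T$ is affine, $\pi_1(T^*)$ is the free product of $\langle\ell\rangle$ and a free group. Let $\Pi_0$ and $\Gamma$ be the preimages of these two factors, so that $\Pi=\Pi_0*_Q\Gamma$. The homomorphism $\rho$ is a retraction of $\Pi_0$ onto $Q$. Together with the identity of $\Gamma$, it defines a homomorphism $\pi_1(\cB^\circ_T)\to\Gamma$ whose restriction over $\DD$ is $\rho$ followed by the inclusion $Q\subset\Gamma$.

\smallskip\noindent\emph{Step 5: conclusion.}
The meridians of $B_0+D_T$ have finite order in $\Gamma$. By Kawamata's covering lemma \cite[Proposition 4.1.12]{Laz04}, there is a finite surjective morphism $\nu:M\to\cB_T$ from a smooth variety such that the pull-back of each component of $B_0+D_T$ is divisible by the corresponding order. We then get a homomorphism $\pi_1(M)\to\Gamma$. The associated covering has finite monodromy over $\nu^{-1}(V)$. So the functions $z_i\circ\nu$ satisfy the hypothesis of Theorem \ref{th:degeneration}, applied to the Stein factorization of $M\to T$.

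We take the images under $\nu$ of the subsets given by that theorem. It follows that every point $y\in B_{t_1}^\circ$ lies on an irreducible subvariety $S\subset B_{t_1}$ of dimension at least $b-p$, such that $\rho$ has finite image on the fundamental group of a smooth dense Zariski open subset of $S$. The closure of $f^{-1}(S\cap\cB^\circ)$ is irreducible and $Q$-finite. It contains $f^{-1}(y)$ and has codimension at most $p$ in $X'_{t_1}$. Such subvarieties pass through the general point of $X'_{t_1}$, and hence $\gd(X_{t_1},Q)\le p$.
\end{proof}

\subsection{The abelian part}\label{subs:abelian}

The following lemma is essentially due to Jiang and Li \cite[\S\S4--5]{JL26}. We include a proof which, like theirs, rests on the decomposition theorem.

\begin{lem}\label{lem:hodge}
Let $f:X\to B$ be a surjective holomorphic map with connected fibres from a compact K\"ahler manifold to a projective manifold. Let $\Phi$ be a smooth fibre and $A$ the image of $\pi_1(\Phi)$ in $\pi_1(X)$. Then $H^1(A,\QQ)$ is a Hodge substructure of $H^1(\Phi,\QQ)$.
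\end{lem}

\begin{proof}
Let $X^\circ\to B^\circ$ be the restriction of $f$ over its regular values, and $\VV=R^1f_*\CC$ on $B^\circ$. It is a variation of Hodge structure, polarized over $\mathbb R$ by a K\"ahler class. By \cite[\S1]{Del87} it is semisimple, and its isotypic components are compatible with the Hodge decomposition. Let $\WW\subset\VV$ be the sum of the isotypic components whose pull-backs to $X^\circ$ extend to local systems on $X$. We write $\WW_X$ for the extension and $W\subset H^1(\Phi,\CC)$ for the stalk. It suffices to prove that $W=H^1(A,\CC)$. The monodromy acts on $H^1(A,\CC)$ through conjugation in $\pi_1(X)$, so $H^1(A,\CC)\subset W$.

Let $Y$ be a K\"ahler resolution of the main component of $X\times_BX$, unchanged over $B^\circ$, and let $p_1:Y\to X$ be the first projection. The decomposition theorem holds for the direct image of the constant sheaf under a proper map from a K\"ahler manifold \cite{Sai90,Sai22}. We use it twice.

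First we apply it to $Y\to B$, where it gives the global invariant cycle theorem. The polarization defines an invariant nondegenerate tensor $c\in H^1(\Phi)\otimes H^1(\Phi)\subset H^2(\Phi\times\Phi)$, which therefore extends to a class in $H^2(Y,\CC)$.

Next we apply it to $p_1$. It shows that $\WW_X[-1]$ is a direct summand of $Rp_{1*}\CC_Y$, compatibly with the projection $R^1p_{1*}\CC=f^*\VV\to f^*\WW$ over $X^\circ$. Projecting our class, we get an element of $H^1(X,\WW_X)$. Its restriction to $\Phi$ is the component of $c$ in $H^1(\Phi)\otimes W$, that is, a surjective map $H_1(\Phi,\CC)\to W$. This map is the restriction of a cocycle on $\pi_1(X)$, so it factors through $H_1(A,\CC)$. Hence $\dim W\le\dim H^1(A,\CC)$.
\end{proof}

\subsection{Proofs of main statements}\label{subs:conclusion}

\begin{proof}[Proof of Theorem \ref{th:projective}]
Locally on $T$, the family is induced from the open subset of a Hilbert scheme which parametrizes smooth connected subvarieties. Two points of a connected component of this subset are joined by a chain of algebraic curves. We may therefore assume that the family is algebraic and that $T$ is a smooth affine curve.

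The group $\pi_1(X_t)$ is then a normal subgroup of $\pi_1(\cX)$, and so is its characteristic subgroup $\Lambda$. Put $\Gamma=\pi_1(\cX)/\Lambda$. Since $\pi_1(X_t)/\Lambda$ embeds in $\Gamma$, the number to be studied is $\gd(X_t,\Gamma)$.

Let $0\in T$ be any point and $p=\gd(X_0,\Gamma)$. Let $g:U\to\BB^p$ be the $\Gamma$-reduction of $X_0$ over a small general ball. A connected component of the preimage of $U$ in the covering is finite over $U$. So the components of $g$ satisfy the hypothesis of Theorem \ref{th:degeneration}, which gives $\gd(X_t,\Gamma)\le\gd(X_0,\Gamma)$ for all $t$. Since the point $0$ was arbitrary, equality holds.
\end{proof}

\begin{rem}
Over an algebraic curve, the proof only requires $\Lambda$ to be a normal subgroup invariant under the monodromy. This is the condition that fails for the product of elliptic curves mentioned in the introduction.
\end{rem}

\begin{proof}[Proof of Theorem \ref{th:kahler}]
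We may assume that the base is a disc, and it suffices to show that $\gd(X_0)=\gd(X_t)$ for very general $t$. We take $G$, $A$ and $Q$ as in Paragraphs \ref{subs:algebraic} and \ref{subs:base}. By Proposition \ref{prop:base} and Lemma \ref{lem:deform}, an open subset of $\cX$ is filled by a smooth family of $Q$-finite submanifolds $\Phi_s$, with $s\in\BB^p\times\DD_\varepsilon$.

Let $t$ be very general or $t=0$, and let $s$ be very general over $t$. For dimension reasons, $\Phi_s$ is a fibre of the $Q$-reduction of $X_t$. Every $G$-finite subset is $Q$-finite, so those which meet $\Phi_s$ are contained in it. Thus
\[
\gd(X_t)=p+\gd(\Phi_s,G).
\]
It remains to prove that $\gd(\Phi_s,G)$ is independent of $s$.

Let $A'\subset G$ be the common image of the groups $\pi_1(\Phi_s)$. It is finitely generated and normal. It has finite image in $Q$, so it is virtually abelian. Choose a characteristic free abelian subgroup $A_0\subset A'$ of finite index, and let $G'$ be the kernel of the conjugation action of $G$ on $A_0/3A_0$. The group $A''=A'\cap G'$ acts on $A_0$ through a finite group of matrices congruent to the identity modulo $3$, hence trivially. Its centre thus has finite index, and its commutator subgroup is finite by Schur's theorem.

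We pass to the finite \'etale covering of $\cX$ defined by $G'$ and replace the $\Phi_s$ by components of their preimages. This does not change the $\Gamma$-dimensions. The image of $\pi_1(\Phi_s)$ is now $A''$, and the map $A''\to H_1(A'',\QQ)$ has finite kernel.

For $t\neq0$, the base of the $Q$-reduction of $X_t$ is Moishezon. Indeed, before passing to the finite covering it was dominated by $B_t$. We apply Lemma \ref{lem:hodge} to a holomorphic model of this reduction, for $t$ very general. It shows that $H^1(A'',\QQ)$ is a Hodge substructure of $H^1(\Phi_s,\QQ)$ for a dense set of parameters $s$. By continuity this holds for all $s$.

Let $\alpha_s$ be the map from $\Phi_s$ to the corresponding quotient of its Albanese torus. An irreducible subvariety of $\Phi_s$ is $G$-finite if and only if its desingularization has trivial image in $H_1(A'',\QQ)$. This happens if and only if $\alpha_s$ is constant on it. Therefore
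\[
\gd(\Phi_s,G)=\dim\alpha_s(\Phi_s)
=\max\Big\{j\ :\ {\textstyle\bigwedge^{2j}}H^1(A'',\QQ)\to H^{2j}(\Phi_s,\QQ)\text{ is nonzero}\Big\}.
\]
The last number is topological, and so does not depend on $s$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:large}]
Assertion $(i)$ is a special case of Theorem \ref{th:kahler}. For $(ii)$ we apply Lemma \ref{lem:deform} with $\Gamma=\pi_1(\cX)$. For every $t$, the fibres of $g$ in $X_t$ are $\Gamma$-finite and have codimension $p=\gd(X_t)$. The very general ones are therefore fibres of the $\Gamma$-reduction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:nef}]
Put $c=\gd(F,\Gamma)+\codim F$, and let $F'$ be a general fibre of the $\Gamma$-reduction of $F$. It has codimension $c$ in $X$. Its normal bundle $\cN$ is nef, being an extension of a nef bundle by a trivial one. The cases $c=0$ and $c=\dim X$ are clear, so we exclude them. We apply Section \ref{sec:sections} to $M=X$ and to a connected component of the covering. Let $\widetilde F$ be a component of the preimage of $F'$, which is a projective manifold, and fix $x\in\widetilde F$.

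Let $E$ be a nef vector bundle on $\widetilde F$. A nonzero section of $L^m\otimes E^*$ restricts, on a general complete intersection curve $C$ of fixed multidegree through $x$, to a nonzero map $E|_C\to L^m|_C$. The image of this map has nonnegative degree, so the section vanishes at $x$ to order at most $\deg L^m|_C$. It follows that $h^0(L^m\otimes E^*)\le C_m\operatorname{rk}E$, with $C_m$ independent of $E$. Symmetric powers of nef bundles are nef, and hence
\[
h_m(x,N)\le\sum_{k<N}h^0\big(\widetilde F,L^m\otimes\operatorname{Sym}^k\cN^*\big)=O(N^c).
\]
Proposition \ref{prop:wronskian} gives $\delta\le c$. Since $X$ is compact, so are the subsets $Y$ of Proposition \ref{prop:general}. The $\dim X-\delta$ vector fields given there are thus tangent to the very general fibres of the $\Gamma$-reduction, and $\gd(X,\Gamma)\le\delta\le c$.
\end{proof}

\end{document}
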